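# The BCOV invariant of Calabi–Yau orbifolds: birational invariance and crepant resolutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We define the BCOV invariant of a projective Calabi–Yau orbifold, of any dimension and with any stabilisers, from the spectra of its twisted sectors. After a topological correction, which vanishes for manifolds, it is a crepant birational invariant. This extends the theorem of Fu and Zhang and proves Yoshikawa's conjecture on crepant resolutions. Modulo logarithms of roots of rational numbers, the correction is an explicit sum of logarithms of Gamma values.

## 1. Introduction

### Known results

The BCOV invariant of a Calabi–Yau manifold was constructed by Fang–Lu–Yoshikawa [FLY] and Eriksson–Freixas–Mourougane [EFM]. Zhang [Z1] extended it to pairs with a smooth pluricanonical divisor and proved its invariance under Atiyah flops. He also compared it with Yoshikawa's invariant [Y1] of K3 double covers of del Pezzo surfaces.

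The best known invariance theorem is due to Fu and Zhang [FZ], building on [Z2]: *birational projective Calabi–Yau manifolds have the same BCOV invariant*. They also treat singular varieties, but there the invariant is defined through a resolution.

An orbifold has its own Laplacian. Yoshikawa [Y2] used it to define a BCOV invariant for Calabi–Yau orbifolds of dimension three with abelian stabilisers. He conjectured that its ratio to the invariant of a crepant resolution depends only on the topological type of the resolution [Y2, Conjecture 8.9], and proved this for Borcea–Voisin orbifolds. Imaike [I] has a related comparison for certain fourfolds. Both [DY] and [FZ] ask for a comparison between the spectral invariant and the one defined by resolution. To my knowledge, no general result was known.

### Definitions

An *orbifold* is a smooth proper Deligne–Mumford stack $V$ over $\mathbb C$ with projective coarse space $|V|$. It may be disconnected and may have generic stabilisers. We use the following conventions.

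- $G_x$ is the stabiliser of $x$. Integrals over a chart $[U/G]$ carry the factor $1/|G|$.
- Singular cohomology is that of $|V|$. As in [Z2], integral $k$-classes are represented by forms with periods in $(2\pi)^{k/2}\mathbb Z$.
- The inertia orbifold $IV$ parametrises pairs $(x,g)$ with $g\in G_x$. Its components are the *sectors*. The orbifold $I_2V=I(IV)$ parametrises triples $(x,g,h)$ with $gh=hg$.
- $\mathsf e$ is the top Chern form of the orbifold over which we integrate.

For a Hermitian bundle $\xi$ on a Kähler orbifold $V$ of dimension $m$, the line $\lambda(V,\xi)=\bigotimes_q\det H^q(V,\xi)^{(-1)^q}$ has a Quillen metric [M1]. We use the volume form $\omega^m/((2\pi)^m m!)$. Put $\lambda_p(V)=\lambda(V,\Omega^p)$. The Hodge decomposition gives
$$\Lambda(V):=\bigotimes_k\det H^k(V,\mathbb C)^{(-1)^kk}=\bigotimes_p\big(\lambda_p(V)\otimes\overline{\lambda_p(V)}\big)^{(-1)^pp}.$$
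The lattices $H^k(V,\mathbb Z)/\text{torsion}$ define a generator $\pm\sigma_V$ of this line. The *BCOV torsion* is $T(V)=\log\|\sigma_V\|$.

A *Calabi–Yau orbifold* is a connected orbifold $\mathcal X$ of dimension $n$, with trivial generic stabiliser, that has a nowhere vanishing section $\gamma$ of $K_{\mathcal X}^d$ for some $d\ge1$. Write $X=|\mathcal X|$ and define
$$\tau(\mathcal X)=T(I\mathcal X)-\frac1{12}\int_{I_2\mathcal X}\mathsf e\,\log\frac{|\gamma|^{2/d}}{v(\gamma)},\qquad v(\gamma)=(2\pi)^{-n}\int_{\mathcal X}|\gamma\bar\gamma|^{1/d}.$$
This is independent of the metric (§3). For manifolds it is the invariant of [FZ]. In Yoshikawa's setting it is the logarithm of his invariant plus a topological constant (§7.2).

Two Calabi–Yau orbifolds are *crepant birational* if a birational map identifies suitable powers of their forms up to a scalar. If all $G_x$ lie in $SL_n$, every birational map does so.

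A *log resolution* is a birational morphism $Y\to X$ from a projective manifold on which $\operatorname{div}\gamma=d\sum_j(a_j-1)D_j$ has simple normal crossings. Then all $a_j>0$. Put
$$D_J=\bigcap_{j\in J}D_j,\qquad w_J=\prod_{j\in J}(a_j^{-1}-1).\tag{1}$$

For a map $p:|V|\to X$ and a generic class $\eta\in H^2(X,\mathbb Q)$, we define in §4 a lattice index $\ell(V)\in\log\mathbb Q_{>0}$. It depends only on $\eta$ and the constructible complex $Rp_*\mathbb Z$. We write $\int d\chi$ for integration against the Euler characteristic.

### New results

**Theorem A.** There is a real function $\phi$ on conjugacy classes of finite subgroups of $GL_n(\mathbb C)$, with $\phi(1)=0$, such that for every Calabi–Yau orbifold the number
$$\hat\tau(\mathcal X)=\tau(\mathcal X)-\int_X\phi(G_x)\,d\chi-\ell(I\mathcal X)+\sum_Jw_J\,\ell(D_J)$$
is independent of the log resolution and of the generic class $\eta$. Crepant birational Calabi–Yau orbifolds have the same $\hat\tau$.

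For manifolds $\hat\tau=\tau$, which recovers the theorem of Fu and Zhang.

Say that two crepant resolutions have the *same topological type* if there is a homeomorphism of the orbifolds that preserves the conjugacy classes of the groups $G_x\subset SL_n$ and lifts to a homeomorphism of the resolutions.

**Theorem B (Yoshikawa's conjecture, in all dimensions and for all stabilisers).** Suppose all $G_x\subset SL_n$, and let $\tilde X\to X$ be a projective crepant resolution. Then
$$\tau(\mathcal X)-\tau(\tilde X)=\int_X\phi(G_x)\,d\chi+\ell(I\mathcal X)-\ell(\tilde X).$$
This number depends only on the topological type of the resolution.

I do not have a closed formula for $\phi$. The total correction, however, is explicit modulo
$$\mathbb L=\{\tfrac1m\log q: m\ge1,\ q\in\mathbb Q_{>0}\}.$$
Write $\equiv$ for congruence modulo $\mathbb L$. On a sector $S$, let $e^{2\pi i\alpha_j}$, with $0<\alpha_j<1$, be the eigenvalues of $g$ on $T\mathcal X$ other than $1$. Set
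$$\mathsf G(\mathcal X)=\sum_S\chi(|S|)\Big(\sum_j(\alpha_j-\tfrac12)\Big)\sum_j\log\frac{\Gamma(\alpha_j)}{\Gamma(1-\alpha_j)}.$$

**Theorem C.** We have $\tau(\mathcal X)-\hat\tau(\mathcal X)\equiv\mathsf G(\mathcal X)$. In particular $\tau(\mathcal X)-\tau(\tilde X)\equiv\mathsf G(\mathcal X)$ in Theorem B.

**Theorem D.** Let $(S,\iota)$ be any K3 surface with an antisymplectic involution, with quotient $X$ and branch curve $C$. Let $\tau(X,C)$ be the invariant of [Z1], and $\tau_M$ that of [Y1]. Then $\tau(X,C)+\log\tau_M(S,\iota)$ depends only on the Betti numbers of $X$ and $C$.

In [Z1, Theorem 0.2], $X$ is del Pezzo and the constant may depend on its complex structure.

**Method.** We join $\mathcal X$ to a manifold by the destackification of Bergh and Rydh, and study each step by deformation to the normal cone, as Zhang did for manifolds [Z2]. The sum over sectors is modelled on Yoshikawa's definition and on Batyrev's orbifold $E$-function. The new points are the treatment of stabilisers, of root stacks, and of lattices. The lattices need care because the comparison isomorphisms are no longer integral.

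## 2. Analytic input

On $IV$ we use equivariant characteristic forms. If $h$ acts by $e^{i\theta}$ on a line with Chern form $x$, then $\mathrm{ch}=e^{x+i\theta}$. The Todd form is $x/(1-e^{-x})$ for $\theta=0$ and $1/(1-e^{-x-i\theta})$ otherwise.

Put $dd^c=\bar\partial\partial/2\pi i$. Bott–Chern classes satisfy $dd^c\tilde\varphi=\varphi(\text{new})-\varphi(\text{old})$ for a change of metrics, and $dd^c\tilde\varphi=\varphi(\text{middle})-\varphi(\text{sub}\oplus\text{quotient})$ for an exact sequence. A quantity *has anomaly* $\int\varphi$ if a change of metrics changes it by $\int\tilde\varphi$.

Let $\zeta_+(\theta,s)=\sum_{k\ge1}k^{-s}\cos k\theta$ and $\zeta_-(\theta,s)=\sum_{k\ge1}k^{-s}\sin k\theta$. Put
$$\mathsf S(\theta,x,s)=2i\sum_{k\text{ even}}\zeta_-(\theta,s-k)\frac{x^k}{k!}+2\sum_{k\text{ odd}}\zeta_+(\theta,s-k)\frac{x^k}{k!}.$$
Its value at $s=0$ is $\mathsf S(\theta,x)=2\,\mathrm{Td}'/\mathrm{Td}-1$. Bismut's additive class $R(\theta,x)$ is the sum of two series. The first is $\partial_s\mathsf S|_{s=0}$. The second is $\mathsf S(\theta,x)$ with the coefficient of $x^k$ multiplied by $\sum_{j=1}^k\frac1{2j}$. Thus $R(-\theta,-x)=-R(\theta,x)$, and
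$$R(\theta,x)=2i\zeta_-'(\theta,0)+(2\zeta_+'+\zeta_+)(\theta,-1)\,x+\cdots.$$
Averaging $\mathsf S(\frac{\theta+2\pi k}r,\frac xr,s)$ over $k\bmod r$ gives $r^{-s}\mathsf S(\theta,x,s)$. Hence
$$\frac1r\sum_k\mathsf S\big(\tfrac{\theta+2\pi k}r,\tfrac xr\big)=\mathsf S(\theta,x),\qquad\frac1r\sum_kR\big(\tfrac{\theta+2\pi k}r,\tfrac xr\big)=R(\theta,x)-\mathsf S(\theta,x)\log r.\tag{2}$$

We use five known theorems. Ma writes his results for effective orbifolds with multiplicities; our convention on integrals absorbs these.

**(Q1) Anomaly formula [M1].** The function $\log\|\cdot\|^2$ on $\lambda(V,\xi)$ has anomaly $-\int_{IV}\mathrm{Td}(V)\,\mathrm{ch}(\xi)$.

We use this formula to define Quillen metrics for all Hermitian metrics on $TV$. We also use it for *split metrics*, meaning metrics on the graded pieces of a filtration. For a split metric on $\xi$, the Quillen metric is the product of those of the graded pieces.

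**(Q2) Immersion formula [M1, BGS].** Let $D\subset V$ be a smooth divisor, and let $\xi_1\to\xi_0$ resolve a vector bundle $\mathcal G$ on $D$. Let $\varsigma$ be the canonical element of $\lambda(\xi_1)\otimes\lambda(\xi_0)^{-1}\otimes\lambda(D,\mathcal G)$. Then $\log\|\varsigma\|^2$ is a sum of integrals over $IV$ and $ID$ of currents constructed locally from the data. These currents vanish where $\xi_1\to\xi_0$ is an isometry, and they vary continuously in smooth families.

For $s_D:\xi\otimes L^{-1}\to\xi$, with $L=\mathcal O(D)$, the formula reads
$$\log\|\varsigma\|^2=-\int_{IV}'\frac{\mathrm{Td}(V)\,\mathrm{ch}(\xi)}{\mathrm{Td}(L)}\log|s_D|^2+\int_{ID}\mathrm{ch}(\xi)\Big(\frac{\widetilde{\mathrm{Td}}}{\mathrm{Td}(L)}-\mathrm{Td}(D)R(L)\Big).\tag{3}$$
The prime omits sectors lying over $D$. The class $\widetilde{\mathrm{Td}}$ belongs to $0\to TD\to TV|_D\to L|_D\to0$. By (Q1), the formula holds for arbitrary metrics.

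**(Q3) Submersion formula [M2].** Quillen metrics vary continuously in holomorphic families. Let $\pi:\Sigma\to S$ be a submersion. Give $T\Sigma$ a split metric whose part on the vertical bundle $T_v$ comes from a Kähler metric. Suppose $R^\bullet\pi_*\mathcal F$ is locally free, and give it the $L^2$ metric. Then the isomorphism
$$\lambda(S,\xi\otimes R^\bullet\pi_*\mathcal F)\to\lambda(\Sigma,\pi^*\xi\otimes\mathcal F)$$
has log squared norm $\int_{IS}\mathrm{Td}(S)\,\mathrm{ch}(\xi)\,\mathcal T(\mathcal F)$. Here $\mathcal T$ is the torsion form. Its degree zero part is the equivariant analytic torsion of the fibre.

**(Q4) Vanishing theorem [Bi].** For a Kähler fibration of manifolds with a fibrewise automorphism of finite order, the equivariant form $\sum_j(-1)^j\mathcal T(\Omega_v^j)$ lies in $\operatorname{im}\partial+\operatorname{im}\bar\partial$.

**(Q5) Arithmetic fixed point formula [KR].** Let $h$ be a diagonal automorphism of finite order of $\Phi=\mathbb P^m$, viewed as a $\mu_N$-action on $\mathbb P^m_{\mathbb Z}$. The equivariant log squared Quillen norm of the integral generator of $\lambda(\Phi,\Omega^j)$ is
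$$\int_{\Phi^h}\mathrm{Td}(\Phi)\,\mathrm{ch}(\Omega^j)R(T\Phi)-2\,\widehat{\deg}\big(\widehat{\mathrm{Td}}(\Phi)\,\widehat{\mathrm{ch}}(\Omega^j)\,\big|\,\Phi^h_{\mathbb Z}\big).$$

### Two elementary computations

Let $x_j,\theta_j$ be the Chern roots and angles of $TV$ on $IV$. We have $\mathrm{Td}(V)\sum_p(-1)^p\mathrm{ch}\,\Omega^p=\mathsf e$. Likewise
$$\begin{aligned}\mathsf b_V&:=\mathrm{Td}(V)\sum_p(-1)^pp\,\mathrm{ch}\,\Omega^p=-\mathsf e\sum_j\frac1{e^{x_j+i\theta_j}-1}\\&=-c_{\mathrm{top}-1}+\mathsf e\Big(\tfrac12\dim V+i\sum_j\zeta_-(\theta_j,0)\Big)-\mathsf e\sum_j\kappa(\theta_j)x_j+\cdots.\end{aligned}\tag{4}$$
Here $\kappa(\theta)=-\zeta_+(\theta,-1)$, so $\kappa(0)=\frac1{12}$. For $\theta\ne0$ we have $\kappa(\theta)=1/(4\sin^2\frac\theta2)$ and $\zeta_-(\theta,0)=\frac12\cot\frac\theta2$. Define
$$\rho(V)=\int_{IV}\mathsf b_V\,R(TV).$$

**Lemma 1.**

(a) For a locally constant function $u$ on $I_2V$,
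$$\int_{I_2V}\mathsf e\,u=\int_{|V|}\frac1{|G_x|}\sum_{gh=hg}u(x,g,h)\,d\chi.$$
This is a rational combination of sums $\sum_{g,h\in B}u(x,g,h)$ over abelian subgroups $B\subset G_x$.

(b) Let $u$ be a function on pairs of roots of unity with mean $u_0$ on every $\mu_m^2$. On $I_2V$, decompose $TV=\bigoplus T_\beta$ according to the characters $\beta$ of $\langle g,h\rangle$. Let $c$ be a Chern form of $I_2V$. Then $u$ may be replaced by $u_0$ in
$$\int_{I_2V}c\sum_\beta u(\beta(g),\beta(h))\,c_1(T_\beta)$$
and in its Bott–Chern version. If the means are only $\equiv u_0$, the first replacement is valid modulo $\mathbb L$.

*Proof.* Part (a) is the orbifold Gauss–Bonnet theorem, followed by Möbius inversion over abelian subgroups.

For (b), let $N$ be divisible by all $|G_x|$. The group $GL_2(\mathbb Z/N)$ acts on $I_2V$ over $V$. It preserves $B=\langle g,h\rangle$ and the bundles $T_\beta$, and it is transitive on the generating pairs of $B$. So we may replace $u(\beta(g),\beta(h))$ by its mean over these pairs. Its mean over $B'\times B'$ is $u_0$ for every subgroup $B'\subset B$. Möbius inversion shows that its mean over generating pairs is also $u_0$. ∎

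Since $\sum_{k\bmod m}\zeta_+(2\pi k/m,s)=m^{1-s}\zeta(s)$, we have
$$\operatorname*{mean}_{(z,e^{i\theta})\in\mu_m^2}\ 1_{z=1}\,\zeta_+(\theta,s)=m^{-1-s}\zeta(s).\tag{5}$$
In particular $1_{z=1}\kappa(\theta)$ has mean $\frac1{12}$. By (Q1), (4) and Lemma 1(b),
$$T(IV)\quad\text{has anomaly}\quad\frac1{12}\int_{I_2V}\mathsf e\,c_1(TV).\tag{6}$$

## 3. The invariant of a pair

A *pair* $(\mathcal Y,\gamma)$ is an orbifold with a meromorphic section $\gamma$ of $K^d_{\mathcal Y}$ such that $\operatorname{div}\gamma=d\sum(a_j-1)D_j$. We require the $D_j$ to be smooth with normal crossings, and all $a_j\ne0$. We keep the notation (1) and write $Jk=J\cup\{k\}$.

Choose metrics on $T\mathcal Y$ and on the bundles $L_j=\mathcal O(D_j)$. Let $s_j$ be the canonical section of $L_j$, and $l_j$ its Chern form. By adjunction, $\gamma\prod s_j^{d(1-a_j)}$ restricts to a nowhere vanishing section $\gamma_J$ of
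$$\Big(K_{D_J}\otimes\bigotimes_{j\in J}L_j^{-a_j}\otimes\bigotimes_{k\notin J}L_k^{1-a_k}\Big)^d.$$
For $k\notin J$ put
$$A_J=\int_{I_2D_J}\mathsf e\log|\gamma_J|^{2/d},\qquad B_{J,k}=\sum_U\Big(\int_U\mathsf e\log|s_k|^2-\int_{U_k}\tilde{\mathsf e}\Big).$$
Here $U$ runs over the components of $I_2D_J$ not lying over $D_k$, and $U_k=\{s_k=0\}\subset U$. The class $\tilde{\mathsf e}$ belongs to $0\to TU_k\to TU\to L_k\to0$. Define
$$\tau(\mathcal Y,\gamma)=\sum_Jw_J\Big(T(ID_J)-\frac1{12}A_J-\frac1{12}\sum_{k\notin J}(a_k-1)B_{J,k}\Big),\tag{7}$$
$$\chi(\mathcal Y,\gamma)=\sum_Jw_J\int_{I_2D_J}\mathsf e,\qquad\rho(\mathcal Y,\gamma)=\sum_Jw_J\,\rho(ID_J).$$
For manifolds, (7) is a rewriting of Zhang's definition.

**Lemma 2.** The number $\tau(\mathcal Y,\gamma)$ is independent of the metrics. One may also use a split metric, if its filtration induces filtrations by subbundles on all $TD_J$.

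*Proof.* Write $\langle J,k\rangle=\int_{I_2D_J}\mathsf e\,l_k$. By the Poincaré–Lelong formula, $A_J$ has anomaly
$$\int_{I_2D_J}\mathsf e\,c_1(TD_J)+\sum_{j\in J}a_j\langle J,j\rangle+\sum_{k\notin J}(a_k-1)\langle J,k\rangle,$$
and $B_{J,k}$ has anomaly $\langle Jk,k\rangle-\langle J,k\rangle$. Components lying over $D_k$ cancel in this difference. By (6), the anomaly of $\tau$ is
$$-\frac1{12}\sum_Jw_J\Big(\sum_{j\in J}a_j\langle J,j\rangle+\sum_{k\notin J}(a_k-1)\langle Jk,k\rangle\Big).$$
It vanishes because
$$w_{Jk}\,a_k+w_J(a_k-1)=0.\tag{8}$$
The same computation applies to split metrics. ∎

Adding a divisor with $a_j=1$ does not change $\tau$. Neither does splitting some $D_j$ into its components; to see this, take $|s_j|=1$ away from $D_j$. Finally,
$$\tau(\mathcal Y,z\gamma)=\tau(\mathcal Y,\gamma)-\tfrac1{12}\chi(\mathcal Y,\gamma)\log|z|^{2/d}\qquad(z\in\mathbb C^*).\tag{9}$$

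## 4. Lattices

Fix a projective variety $X$. In §§4–6 all orbifolds come with a map to $X$.

A *local term* attached to some geometric data over $X$ is a number $\int_X\psi\,d\chi$. Here $\psi$ is constructible, and $\psi(x)$ is determined by the restriction of the data over an arbitrarily small analytic neighbourhood of $x$. For a pair, the data are the orbifold, the $D_j$ and the $a_j$. We write $A\approx B$ if $A-B$ is a local term whose function $\psi$ takes values in $\mathbb L$.

For $K\in D^b_c(X,\mathbb Z)$, the line $\det R\Gamma(X,K_{\mathbb Q})$ has an integral generator $\pm\epsilon(K)$. For an isomorphism $u:K_{\mathbb Q}\to K'_{\mathbb Q}$, determinants taken in integral generators satisfy
$$\log|\det R\Gamma(u)|=\int_X\log|\det u_x|\,d\chi.\tag{10}$$
Indeed, this is clear when $u$ is a scalar, so we may assume that $u$ is integral. Its cone then has finite stalks. Both sides are additive over the cells of an adapted triangulation, and they agree on each cell.

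The weight $k$ in the definition of $\Lambda(V)$ prevents such a formula for $\sigma_V$. We therefore introduce a second generator.

For $p:|V|\to X$ put $K_V=Rp_*\mathbb Z$ and $K^i={}^p\!H^i(K_V)$. The space $|V|$ is a rational homology manifold, so the decomposition and hard Lefschetz theorems apply [BBD, §6.2]. Thus $H^k(V,\mathbb Q)$ has a filtration with graded pieces $H^j(X,K^i_{\mathbb Q})$, $i+j=k$. Moreover
$$\eta^j:H^{-j}(X,K^i_{\mathbb Q})\to H^j(X,K^i_{\mathbb Q})$$
is bijective for ample $\eta$. It is therefore bijective on a dense Zariski open subset of $H^2(X,\mathbb Q)$. We call $\eta$ *generic* if this holds for the finitely many $V$ in the argument at hand.

These maps trivialise $\bigotimes_j\det H^j(X,K_{\mathbb Q}^i)^{(-1)^jj}$. Splitting the weight $k$ as $i+j$, we obtain a rational isomorphism
$$\Lambda(V)\cong\bigotimes_i\det R\Gamma(X,K_{\mathbb C}^i)^{(-1)^ii}.$$
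Let $\sigma_V^\eta$ correspond to $\bigotimes_i\epsilon(K^i)^{(-1)^ii}$. Define
$$T^\eta(V)=\log\|\sigma^\eta_V\|,\qquad\ell(V)=\log|\sigma_V/\sigma_V^\eta|=T(V)-T^\eta(V).$$
Let $\tau^\eta$ be (7) with $T^\eta$ in place of $T$. Then $\tau^\eta\equiv\tau$.

The generator $\sigma^\eta$ is equally defined for sums of even shifts of the complexes $K_V$. It has three properties.

**(L1)** A rational isomorphism $u$ between such complexes preserves $\sigma^\eta$ up to a rational factor. The logarithm of the absolute value of this factor is a local term with values in $\mathbb L$. This holds because $u$ commutes with $\eta$, so that we can apply (10) to each ${}^p\!H^i(u)$.

**(L2)** We have $\sigma^\eta(K[-2j])=\sigma^\eta(K)\otimes\epsilon(K)^{2j}$, because $\epsilon(K)=\bigotimes_i\epsilon(K^i)^{(-1)^i}$.

**(L3)** We have $\log\|\epsilon(K_V)\|\approx0$ for the Quillen metric on $\bigotimes_p\lambda_p(V)^{(-1)^p}$. This metric has zero anomaly. It equals the $L^2$ metric of any Kähler form, since $\partial$ is exact on each nonzero eigenspace of the Laplacian. Poincaré duality is an $L^2$ isometry. So $\|\epsilon\|^2$ is the absolute determinant of the duality isomorphism $K_{V,\mathbb Q}\to\mathbb DK_{V,\mathbb Q}[-2\dim V]$, and (10) applies.

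**Remark 3.** We apply (L1) only to the blow-up and projective bundle formulas. For manifolds, these formulas and Poincaré duality hold over $\mathbb Z$. Hence, when all orbifolds involved are manifolds, every relation $\approx$ below is an equality, and it also holds with $T$ in place of $T^\eta$.

## 5. Reduction to the normal bundle

Let $(\mathcal Y,\gamma)$ be a pair. Let $Z$ be a connected closed suborbifold of codimension $c$ that has normal crossings with the $D_j$. Suppose it lies in exactly $D_1,\dots,D_b$. Assume that
$$a_*=c+\sum_{j\le b}(a_j-1)\ne0.$$
This is automatic if all $a_j>0$.

A *stacky blow-up* $f:\mathcal Y'\to\mathcal Y$ is either the blow-up of $Z$ or, when $Z=D_1$, the $r$-th root stack along $Z$. Then $(\mathcal Y',\gamma)$ is a pair. The reduced preimage $E$ of $Z$ has coefficient $a_E=a_*$ in the first case and $a_E=ra_*$ in the second.

Let $N$ be the normal bundle of $Z$. Let $M\to\mathbb C$ be the deformation to the normal cone, with $M_t=\mathcal Y$ for $t\ne0$ and $M_0=N$. Take local coordinates $(x,z)$ with $Z=\{x=0\}$ and $D_j=\{x_j=0\}$ for $j\le b$. On $M$ put $x=ty$. Then $\gamma_t=t^{-da_*}\gamma$ extends across $t=0$, with limit of the form
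$$\gamma_0=u(z)\prod_{j\le b}y_j^{d(a_j-1)}\,(dy\wedge dz)^d.\tag{11}$$
Thus $P=\mathbb P(N\oplus\mathcal O)$ with $\gamma_0$ is a pair. Its divisor at infinity $H_\infty$ has $a_\infty=-a_*$. Let $P'\to P$ be the corresponding stacky blow-up of the zero section.

**Proposition 4.** We have $\chi(\mathcal Y',\gamma)=\chi(\mathcal Y,\gamma)$, and
$$\tau^\eta(\mathcal Y',\gamma)-\tau^\eta(\mathcal Y,\gamma)\approx\tau^\eta(P',\gamma_0)-\tau^\eta(P,\gamma_0).$$
The same relation holds for $\rho$, as an equality.

*Proof.* Put $\mathcal Y_t=\mathcal Y$ for $t\ne0$ and $\mathcal Y_0=P$. Take a small compact neighbourhood $C$ of $Z\times\{|t|\le1\}$ in $M$, with slices $C_t$. Using partitions of unity, choose Hermitian metrics for $\mathcal Y_t$ and $\mathcal Y_t'$ as follows.

- Near $C$ they depend smoothly on $t$, and $|s_\infty|=1$ near $C_0$.
- Outside $C_t$ the two tangent metrics agree, the functions $|s_j|$ agree, and $|s_E|=1$.

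**Step 1: reduction to a continuity statement.** Let $V$ be a component of $ID_J$ not lying over $Z$, and let $Z_V$ be the preimage of $Z$ in it. The corresponding component $V'$ for $\mathcal Y'$ is the stacky blow-up of $V$ along $Z_V$, as one sees in a linear chart. Let $E_V\subset V'$ be the reduced preimage of $Z_V$.

The trace map splits the triangle $K_V\to K_{V'}\oplus K_{Z_V}\to K_{E_V}$ over $\mathbb Q$. We get exact sequences
$$0\to H^{p,q}(V)\to H^{p,q}(V')\oplus H^{p,q}(Z_V)\to H^{p,q}(E_V)\to0.\tag{12}$$
They define an element of $\lambda_p(V')\lambda_p(Z_V)\lambda_p(V)^{-1}\lambda_p(E_V)^{-1}$. Let $\delta_p$ be its log squared norm. By (L1),
$$T^\eta(V')-T^\eta(V)\approx T^\eta(E_V)-T^\eta(Z_V)+\sum_p(-1)^pp\,\delta_p,\tag{13}$$
with an error independent of the metrics.

Substitute the right side of (13) into $\tau^\eta(\mathcal Y_t',\gamma_t)-\tau^\eta(\mathcal Y_t,\gamma_t)$, and call the result $\Delta(t)$. It is a fixed linear combination of three kinds of terms:

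1. integrals supported over $C_t$, coming from the $A_J$ and $B_{J,k}$;
2. torsions $T^\eta$ of orbifolds lying over $Z$, which do not depend on $t$ except through their metrics;
3. the numbers $\delta_p(t)$.

The first two kinds are continuous in $t$. Suppose the third is too. By Lemma 2 and (9), for $t\ne0$,
$$\Delta(t)=\Delta(1)+\tfrac{a_*}{12}\big(\chi(\mathcal Y',\gamma)-\chi(\mathcal Y,\gamma)\big)\log|t|^2.$$
Continuity at $0$ forces the two Euler numbers to agree, and gives $\Delta(0)=\Delta(1)$. The difference of the $\rho$'s is an integral supported over $C_t$ and is constant for $t\ne0$, so the same argument applies to it.

It remains to prove that $\delta_p(t)$ is continuous. We drop $t$ and write $Z,E$ for $Z_V,E_V$.

**Step 2: the norm of $f^*:\lambda(V,\xi)\to\lambda(V',f^*\xi)$ is continuous, for $\xi=\Omega^p_V$.** Let $W$ be the blow-up of $V\times\mathbb P^1$ along $Z\times\infty$. In the root case, take in addition the $r$-th root along the strict transform of $Z\times\mathbb P^1$. Let $q:W\to V$ be the projection.

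Write the fibre at infinity as $W_\infty=A+Q$, with $Q$ exceptional. Then $(W_0,A)=(V,V')$ for a blow-up, and $(W_0,A)=(V',V)$ for a root.

The map $W\to V\times\mathbb P^1$ has derived direct image of $\mathcal O$ equal to $\mathcal O$. Hence $q^*\xi(-W_0)\cong q^*\xi(-A-Q)$ is acyclic. The bundle $q^*\xi(-A)|_Q$ is acyclic too, because $\mathcal O(-A)|_Q$ is pulled back from $\mathcal O(-1)$ on a projective bundle of positive fibre dimension. So $q^*\xi(-A)$ is acyclic. Restriction therefore identifies $\lambda(W,q^*\xi)$ with both $\lambda(V,\xi)$ and $\lambda(V',f^*\xi)$, compatibly with $f^*$.

Give $\mathcal O(W_0)\cong\mathcal O(A)\otimes\mathcal O(Q)$ the pulled-back Fubini–Study metric. Outside $q^{-1}(C_t)$, arrange that $|s_Q|=1$ and that $TW$ has the product metric. Near $q^{-1}(C)$, let all metrics depend smoothly on $t$.

Apply (3) to $(W_0,q^*\xi)$, and subtract (3) for $(A,q^*\xi)$ and for $(Q,q^*\xi(-A))$. All Quillen metrics on $W$ cancel. This expresses $\pm\log\|f^*\|^2$ through the Quillen norm of an acyclic bundle on $Q$ and a sum of integrals. The former is continuous by (Q3).

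Outside $q^{-1}(C_t)$, only the first terms of (3) for $W_0$ and $A$ survive. They are exchanged by inversion on $\mathbb P^1$, so they cancel after integration over $\mathbb P^1$. The remaining integrals are supported near $C$ and are continuous in $t$.

**Step 3: from $f^*\Omega^p_V$ to $\Omega^p_{V'}$.** In suitable local frames, the inclusion $f^*\Omega_V^p\subset\Omega^p_{V'}$ is diagonal, and its entries are powers of the equation of $E$. Hence the sheaves
$$\mathcal F_j=f^*\Omega^p_V+\Omega^p_{V'}(-jE)$$
are locally free. They form a finite chain from $\Omega_{V'}^p$ to $f^*\Omega^p_V$, whose quotients $\mathcal G_j$ are vector bundles on $E$.

Give all $\mathcal F_j$ the metric of $\Omega^p_V$ outside $C_t$. By (Q2), the isomorphism
$$\lambda_p(V')\cong\lambda(V',f^*\Omega_V^p)\otimes\bigotimes_j\lambda(E,\mathcal G_j)$$
has continuous norm.

By (12), the restriction map $\Omega^p_{V'}/f^*\Omega^p_V\to\Omega_E^p/f^*\Omega^p_Z$ is bijective on cohomology. As $t$ varies, it is a morphism of flat families of sheaves with proper support. So the induced isomorphism $\bigotimes_j\lambda(E,\mathcal G_j)\cong\lambda_p(E)\lambda_p(Z)^{-1}$ is holomorphic in $t$. Its norm is continuous by (Q3).

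These two isomorphisms and $f^*$ compose to the isomorphism defining $\delta_p$. ∎

## 6. The models

A *model* over $Z$ is a pair $(P,\gamma_0)$ as in (11), or, when $c=b=1$, its $r$-th root along the zero section. Put $r=1$ in the first case. The fibre $F$ is then $\mathbb P^c$. In the second case it is the *teardrop*, that is, $\mathbb P^1$ with one orbifold point of order $r$.

Both pairs on the right of Proposition 4 are models. Indeed, the blow-up of the zero section of $P$ is the model $\mathbb P(\mathcal O(-1)\oplus\mathcal O)$ over $\mathbb P(N)$.

**Proposition 5.** For a model, $\tau^\eta(P,\gamma_0)$ is a local term, and $\tau(P,\gamma_0)\equiv\rho(P,\gamma_0)$. If $P$ is a manifold, then $\tau=\tau^\eta=\rho$.

We use split metrics. Choose a metric on $N$ whose quotient metric on $L_1\oplus\dots\oplus L_b$ is an orthogonal sum. On projective fibres use the Fubini–Study metrics, both for $T_v$ and for the hyperplane bundles. On the teardrop, fix once and for all rotation invariant metrics, with Kähler form the curvature of a positive metric on $\mathcal O(H_\infty)$. The vertical metrics then come from Kähler metrics on $P$.

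### 6.1 Torsion of the sectors

Each sector $\Sigma$ of a stratum of $P$ fibres over a sector $S$ of a stratum of $Z$. The map $\pi:\Sigma\to S$ is one of the following:

- (a) a projective bundle;
- (b) a teardrop bundle;
- (c) the gerbe of $r$-th roots of a line bundle.

Let $\Phi$ be the fibre, and put $\nu(\Phi)=\dim H^\bullet(\Phi)$. Powers of the hyperplane class trivialise the bundles $R^j\pi_*\Omega_v^j$. Let $n_j$ be their $L^2$ norms, which are constant. Put
$$\mathcal T_j=\mathcal T(\Omega^j_v)+(-1)^j\log n_j^2,\qquad T_h(\Phi)=\sum_j(-1)^jj\,\mathcal T_j^{(0)},\qquad\rho_h(\Phi)=\int_{\Phi^h}\mathsf b_\Phi R(T\Phi).$$
Here $\Phi^h$ is the fibre of $I\Sigma\to IS$, and $(0)$ denotes the degree zero part.

**Lemma 6.** We have
$$T^\eta(\Sigma)\approx\nu(\Phi)T^\eta(S)+\int_{IS}\mathsf e\,T_h(\Phi),\qquad\rho(\Sigma)\equiv\nu(\Phi)\rho(S)+\int_{IS}\mathsf e\,\rho_h(\Phi).$$
In case (a) the second relation is an equality.

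*Proof.* In case (c), only the $L^2$ products change, by the factor $1/r$. So $T^\eta$ changes by $-\frac12\dim S\cdot\chi(|S|)\log r$, and $\rho$ does not change. Assume now (a) or (b).

*The torsion.* By (Q3), the isomorphism $\lambda(S,\xi)^{(-1)^j}\to\lambda(\Sigma,\pi^*\xi\otimes\Omega^j_v)$ has log squared norm
$$D(\xi,j)=\int_{IS}\mathrm{Td}(S)\,\mathrm{ch}(\xi)\,\mathcal T_j.$$
We claim that
$$\sum_j(-1)^jD(\xi,j)=0.\tag{14}$$

In case (a), $\prod n_j=1$ by Poincaré duality. Each component of $IS$ has a generically finite cover by a projective manifold. Torsion forms commute with base change, so (14) follows from (Q4) on these covers.

In case (b), the fibrewise Euler field is a section of $T_v$ with divisor $H_0+H_\infty$, where $H_0$ is the root of the zero section. Its derivative is $1/r$ along $H_0$ and $-1$ along $H_\infty$. Apply (3) to this section and $\pi^*\xi$.

The first integral vanishes, because its integrand is a function times a form pulled back from the base. We have $\widetilde{\mathrm{Td}}=-2\log r\cdot\mathrm{Td}(S)\,\mathrm{Td}'(T_v)$ on $H_0$, and $\widetilde{\mathrm{Td}}=0$ on $H_\infty$. Let $(\theta,x)$ be the angle and Chern class of $N$. The second integral in (3) is then the integral over $IS$ of $\mathrm{Td}(S)\,\mathrm{ch}(\xi)$ times
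$$-\frac1r\sum_k\big((\mathsf S+1)\log r+R\big)\big(\tfrac{\theta+2\pi k}r,\tfrac xr\big)-R(-\theta,-x).$$
By (2) this expression equals $-\log r$. So $\log\|\varsigma\|^2=-\chi(S,\xi)\log r$.

On the other hand, the exact sequence in question is the residue sequence of $\Omega^1_v(\log(H_0+H_\infty))$. Its boundary map gives our generator of $R^1\pi_*\Omega^1_v$, up to a unit complex number. The $L^2$ products on $H_0$ are $1/r$ times those on $S$. Hence
$$\log\|\varsigma\|^2=D(\xi,1)-D(\xi,0)-\chi(S,\xi)\log r.$$
This proves (14).

The graded pieces of $\Omega^p_\Sigma$ are $\pi^*\Omega^k_S\otimes\Omega^j_v$ with $k+j=p$. By (14),
$$\sum_{k,j}(-1)^{k+j}(k+j)D(\Omega_S^k,j)=\sum_j(-1)^jj\int_{IS}\mathsf e\,\mathcal T_j=\int_{IS}\mathsf e\,T_h(\Phi).$$
Now apply (L1)–(L3) to the rational isomorphism $K_\Sigma\cong\bigoplus_{j<\nu(\Phi)}K_S[-2j]$. This gives the first relation.

*The class $R$.* We have $\mathsf b_\Sigma=\mathsf b_S\mathsf e_v+\mathsf e_S\mathsf b_v$ and $R(T\Sigma)=R_S+R_v$. The four products contribute as follows.

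- $\mathsf b_SR_S\mathsf e_v$ gives $\nu(\Phi)\rho(S)$.
- $\mathsf e_S\mathsf b_vR_v$ gives $\int\mathsf e\,\rho_h(\Phi)$.
- $\mathsf e_SR_S\mathsf b_v$ gives $0$. Indeed, $\int_{\Phi^h}\mathsf b_v=\sum_{j<\nu(\Phi)}j$ by the Lefschetz formula, and $R_S^{(0)}$ is odd under $h\mapsto h^{-1}$.
- $\mathsf b_S\mathsf e_vR_v$ gives $\int_{IS}\mathsf b_S\,\pi_*(\mathsf e_vR_v)$.

In case (a), the splitting principle and torus localisation give
$$\pi_*(\mathsf e_vR_v)=\sum_{j\ne k}R(\theta_j-\theta_k,x_j-x_k)=0.$$
In case (b), $\mathsf e_v$ is dual to $H_0+H_\infty$, so (2) gives $\pi_*(\mathsf e_vR_v)=-\mathsf S(\theta,x)\log r$. The number $\int_{IS}\mathsf b_S\,\mathsf S(\theta,x)$ lies in a cyclotomic field. Galois conjugation acts on it by permuting sectors through $h\mapsto h^k$, so it is rational. ∎

### 6.2 Reduction to the fibre

Index the horizontal divisors of $P$ by sets $J$, and the vertical ones by sets $K$. The stratum $P_{J,K}$ fibres over a stratum $Z_K$ of $Z$, with fibre $F_J$. Let $F_J^g$ and $F_J^{g,h}$ be the fibres of the induced maps on $I$ and $I_2$. The number
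$$m_J=\int_{F_J^{g,h}}\mathsf e=\nu(F_J^g)$$
does not depend on $g,h$. It equals $c+1-|J|$ for $\mathbb P^c$. For the teardrop it equals $r+1$, $r$ and $1$ for $J=\emptyset$, $\{0\}$ and $\{\infty\}$ respectively.

In both cases
$$\sum_Jw_Jm_J=0.\tag{15}$$
For $\mathbb P^c$, count torus fixed points. The left side becomes the sum of the $c+1$ numbers $a_1,\dots,a_b,1,\dots,1,-a_*$ divided by their product, and that sum is $0$. For the teardrop the left side is $(r+1)+r(\frac1{ra_*}-1)+(-\frac1{a_*}-1)=0$.

Let $A_J(g,h)$ and $B_{J,j}(g,h)$ be the integrals of §3 taken over $F_J^{g,h}$, for the monomial form in unitary coordinates. Put
$$t(g,h)=\sum_Jw_J\Big(T_h(F_J^g)-\tfrac1{12}A_J(g,h)-\tfrac1{12}\sum_{j\notin J}(a_j-1)B_{J,j}(g,h)\Big),$$
$$\varrho(g,h)=\sum_Jw_J\,\rho_h(F_J^g).$$
These depend only on $r$, the $a_j$, and the action of $g,h$ on the fibre of $N$ with its hyperplanes.

For split metrics, $\mathsf e$ is the product of a vertical factor and a horizontal factor. The horizontal factor has top degree on the base. Also $\log|\gamma_{J,K}|$ is the sum of the corresponding function on the fibre and a function on $Z_K$ that does not depend on $J$. Hence:

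- $A_{J,K}$ equals $\int_{I_2Z_K}\mathsf e\,A_J(g,h)$ plus $m_J$ times a number independent of $J$.
- The $B$-term of a horizontal divisor $j$ equals $\int_{I_2Z_K}\mathsf e\,B_{J,j}(g,h)$.
- The $B$-term of a vertical divisor equals $m_J$ times a number independent of $J$.

Now use Lemma 6. All multiples of $m_J$ cancel by (15), and we obtain
$$\tau^\eta(P,\gamma_0)\approx\sum_Kw_K\int_{I_2Z_K}\mathsf e\,t,\qquad\rho(P,\gamma_0)\equiv\sum_Kw_K\int_{I_2Z_K}\mathsf e\,\varrho.\tag{16}$$
The second relation is an equality if $r=1$.

By Lemma 1(a), $\tau^\eta(P,\gamma_0)$ is a local term. By the same lemma and Remark 3, the rest of Proposition 5 follows from the next statement.

**Lemma 7.** Let a finite abelian group $B$ act diagonally on $F$. Then $\sum_{g,h\in B}(t-\varrho)(g,h)$ is $0$ if $r=1$, and lies in $\mathbb L$ in general.

*Proof.* First let $r=1$. It suffices to sum over the pairs that generate a given subgroup, which we rename $B$. Then $F_J^{g,h}=F_J^B$ is a disjoint union of coordinate subspaces, with an evident model over $\mathbb Z$.

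By (Q5), (4) and the averaging that gave (6), the mean of $(T_h-\rho_h)(F_J^g)$ over these pairs is
$$\tfrac2{12}\,\widehat{\deg}\big(\hat{\mathsf e}\,\hat c_1(TF_J)\,\big|\,F^B_J\big).$$
Thus this term is $2\widehat{\deg}$ of the arithmetic version of its anomaly.

The same is true of $A_J$, because $\gamma_J$ is a trivialisation over $\mathbb Z$. It is true of $B_{J,k}$ as well, by the arithmetic intersection formula for the section $s_k$:
$$2\widehat{\deg}(\hat{\mathsf e}\,\hat l_k\,|\,U)=2\widehat{\deg}(\hat{\mathsf e}\,\hat l_k\,|\,U_k)+\int_{U_k}\tilde{\mathsf e}-\int_U\mathsf e\log|s_k|^2.$$
So the cancellation in the proof of Lemma 2 shows that the sum is $0$. This completes Proposition 5 for $r=1$.

Now let $r>1$, with $B$ acting through a character $\beta$. Let $\mathcal C_a$ be the pair $[F/B]$ with the form $(x^a\,dx/x)^d$, where $x$ is the coordinate on $\mathbb P^1$. Put $\tau^*=\tau-\rho$. By (16), the sum in the lemma is $\equiv|B|\,\tau^*(\mathcal C_a)$ with $a=a_*$.

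Take the $r$-th root of $\mathcal C_a$ at infinity. The result is $[\mathbb P^1/\tilde B]$, where $\tilde B=\{(g,z):z^r=\beta(g)\}$. Proposition 4, together with the automorphism $g\mapsto g^{-1}$ of $B$, gives
$$\tau^*([\mathbb P^1/\tilde B])-\tau^*(\mathcal C_a)\equiv\tau^*(\mathcal C_{-a})-\tau^*([\mathbb P^1/B]).$$
The two outer terms lie in $\mathbb L$ by the case $r=1$. So $\tau^*(\mathcal C_a)+\tau^*(\mathcal C_{-a})\equiv0$.

It remains to show that $\tau^*(\mathcal C_a)$ is independent of $a$ modulo $\mathbb L$. Use the metrics
$$|s_\infty|^2=(1+|x|^2)^{-1},\qquad|s_0|^r=|x|\,|s_\infty|,\qquad|x\partial_x|=|s_0|\,|s_\infty|.$$
Then $|\gamma_\emptyset|=1$. All terms of (7) supported at $0$ or $\infty$ lie in $\mathbb Q\log r$. The Euler form is a multiple of the Fubini–Study form $\omega_{FS}$. So the remaining dependence on $a$ is through a multiple of $\int\omega_{FS}\log|x|^2$, which is $0$. ∎

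Propositions 4 and 5 and Remark 3 give the main technical result.

**Theorem 8.** Under a stacky blow-up of a pair, $\chi$ is unchanged, $\tau^\eta$ changes by a local term, and $\tau-\rho$ changes by an element of $\mathbb L$. Under an ordinary blow-up of a manifold, $\tau-\rho$ and $\tau^\eta-\rho$ are unchanged.

A disconnected centre is treated one component at a time. The model terms add, and the errors in (13) add up to the error for the simultaneous blow-up. So the local function depends neither on the order of the components nor on which local branches are connected globally.

## 7. Proofs of the theorems

### 7.1 Theorem A

Let $(Y,\gamma)$ be a pair with $Y$ a manifold and all $a_j>0$. Put
$$\tau_{\rm bir}=\tau(Y,\gamma)-\rho(Y,\gamma)+\tfrac1{12}\chi(Y,\gamma)\log v(\gamma).$$
Consider two such pairs related by a birational map that identifies the forms. By embedded resolution and weak factorisation [AKMW, Theorem 0.3.1], they are joined by blow-ups and blow-downs of projective manifolds, with centres having normal crossings with the divisors. If both pairs map to $X$, so do all the intermediate manifolds.

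By Theorem 8 and (9), $\tau_{\rm bir}$ is therefore a crepant birational invariant. In the same way, $\sum w_J\ell(D_J)=\tau(Y,\gamma)-\tau^\eta(Y,\gamma)$ is independent of the log resolution. It remains to find $\phi$ such that $\hat\tau(\mathcal X)=\tau_{\rm bir}$.

First, $\rho(Y,\gamma)$ is a local term. Put $R_1=2\zeta'(-1)+\zeta(-1)$. By (4), $\rho(D_J)=-R_1\int_{D_J}c_1c_{\mathrm{top}-1}$. In cohomology,
$$c_1(D_J)=-\sum_{j\in J}a_jl_j-\sum_{k\notin J}(a_k-1)l_k,$$
and for $k\notin J$,
$$\int_{D_J}c_{\mathrm{top}-1}\,l_k=\chi(D_{Jk})+\int_{D_{Jk}}c_{\mathrm{top}-1}\,l_k.$$
With (8) this gives the local term
$$\rho(Y,\gamma)=-R_1\sum_Jw_J\Big(\sum_{j\in J}a_j\Big)\chi(D_J).$$

Next we use destackification [BR, Theorem B]; for abelian stabilisers it is [Be, Theorem 1.2]. It provides a sequence of stacky blow-ups $\mathcal X^\sharp\to\mathcal X$ with the following properties.

- The centres have normal crossings with the exceptional divisors.
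- The space $Y=|\mathcal X^\sharp|$ is a projective manifold.
- The exceptional divisors map to a simple normal crossing divisor in $Y$, and $\mathcal X^\sharp\to Y$ is an iterated root stack along it.
- The sequence is functorial for smooth stabiliser-preserving morphisms, including those between non-proper stacks.

All $a_j$ remain positive along this chain, and $v(\gamma)$ is unchanged. Applying Theorem 8 to each step gives $\chi(\mathcal X,\gamma)=\chi(Y,\gamma)$, and
$$\tau^\eta(\mathcal X,\gamma)=\tau^\eta(Y,\gamma)-\rho(Y,\gamma)+\int_X\psi\,d\chi,\qquad\tau(\mathcal X)-\rho(I\mathcal X)\equiv\tau_{\rm bir}.\tag{17}$$
The value $\psi(x)$ depends only on the chain over a neighbourhood of $x$. The $a_j$ are determined by the chain, since $\gamma$ has no zeros on $\mathcal X$.

By Luna's slice theorem, $x$ has a stabiliser-preserving étale neighbourhood in common with the origin of $[\mathbb C^n/G_x]$. By functoriality, $\psi(x)$ depends only on the conjugacy class of $G_x$. Call it $\phi(G_x)$. The chain is trivial where $G_x=1$, so $\phi(1)=0$.

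The first formula in (17) now says that $\hat\tau(\mathcal X)=\tau_{\rm bir}$. ∎

### 7.2 Theorem B

The formula is Theorem A with $Y=\tilde X$. The integral of $\phi$ depends only on the topological type, so it remains to treat the lattice indices.

Stratify $X$ by the conjugacy class of $G_x$. The complex $K_{I\mathcal X}$ is constructible for this stratification. So is $K_{\tilde X}$, for the following reason. Locally $X=\mathbb C^k\times\mathbb C^{n-k}/G$. Contract a coordinate vector field of $\mathbb C^k$ with the volume form. The result is a $G$-invariant form, and such forms extend holomorphically to any resolution [St, §1]. Since the resolution is crepant, the vector field lifts to $\tilde X$. The flows of these lifts trivialise $\tilde X\to X$ along the stratum.

A homeomorphism as in the definition of topological type preserves the strata and both complexes. It therefore preserves their perverse truncations. Choose $\eta$ generic for both resolutions. Then $\ell(I\mathcal X)$ and $\ell(\tilde X)$ are the same on both sides. ∎

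**Comparison with Yoshikawa's definition.** For a Ricci-flat metric $|\gamma|$ is constant, so
$$\tau(\mathcal X)=T(I\mathcal X)+\tfrac1{12}\chi(|I\mathcal X|)\log\mathrm{Vol}(\mathcal X).\tag{18}$$
Let $v_k$ be the $L^2$ covolume of the lattice in $H^k(V,\mathbb R)$. Then
$$T(V)=\log T_{\rm BCOV}(V)+\sum_k(-1)^kk\log v_k,\qquad\log T_{\rm BCOV}=-\sum(-1)^{p+q}pq\,\zeta_{p,q}'(0).$$
By Poincaré duality, $v_kv_{2\dim V-k}$ is a rational topological invariant of the orbifold.

Let $\mathcal X$ be a threefold with $b_1=0$ and all $G_x\subset SL_3$. Up to topological constants, its sectors contribute as follows.

- The main sector contributes $\log\big(T_{\rm BCOV}\,\mathrm{Vol}^{-3}v_2^{-2}\big)$.
- A curve contributes minus the logarithm of the product of its analytic torsion and its volume.
- A point contributes nothing.

So (18) is the logarithm of the invariant $\tau^{\rm orb}_{\rm BCOV}$ of [Y2], plus a topological constant. Different normalisations of the metric only alter this constant. Hence Theorem B proves [Y2, Conjecture 8.9].

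### 7.3 Theorem C

By (17) it suffices to show that $\rho(I\mathcal X)\equiv\mathsf G(\mathcal X)$. Insert (4) into the definition of $\rho$. The term containing $\frac12\dim V$ is odd under $h\mapsto h^{-1}$ and drops out. We get
$$\rho(I\mathcal X)=-\int_{I_2\mathcal X}c_{\mathrm{top}-1}\sum_j(2\zeta_+'+\zeta_+)(\theta_j,-1)\,x_j-2\int_{I_2\mathcal X}\mathsf e\sum_{j,k}\zeta_-(\theta_j,0)\,\zeta_-'(\theta_k,0).$$
Here $j,k$ run over the eigenlines of $T\mathcal X$ fixed by $g$, and the $\theta_j$ are the angles of $h$.

By (5) and Lemma 1(b), the first integral is $\equiv R_1\int c_{\mathrm{top}-1}\,c_1(T\mathcal X)=0$.

For the second integral, let $\zeta_H$ be the Hurwitz zeta function. Define an odd function of $\alpha\in\mathbb R/\mathbb Z$ by $o(s,0)=0$ and
$$o(s,\alpha)=\tfrac12\big(\zeta_H(s,\alpha)-\zeta_H(s,1-\alpha)\big)\qquad(0<\alpha<1).$$
For $0<\alpha<1$ we have $o(0,\alpha)=\frac12-\alpha$, and Lerch's formula gives $o'(0,\alpha)=\frac12\log\frac{\Gamma(\alpha)}{\Gamma(1-\alpha)}$. If $m\theta\in2\pi\mathbb Z$, then
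$$\zeta_-(\theta,s)=-i\,m^{-s}\sum_{k\bmod m}e^{ik\theta}\,o(s,k/m).$$

Take an abelian subgroup $B\subset G_x$ and two of its eigenlines. Let $\bar B\subset(\mathbb R/\mathbb Z)^2$ be the image of $B$ under the two characters, and let $m$ be its order.

The annihilator of $\bar B$ in $(\mathbb Z/m)^2$ consists of the pairs $m(-\alpha',\alpha)$ with $(\alpha,\alpha')\in\bar B$. Indeed, these pairs annihilate $\bar B$ because its preimage in $\mathbb R^2$ is a lattice of covolume $1/m$. And the annihilator has exactly $m$ elements. Orthogonality of characters now gives
$$\frac1m\sum_{(\alpha,\alpha')\in\bar B}\zeta_-(2\pi\alpha,0)\,\zeta_-(2\pi\alpha',s)=m^{-s}\sum_{(\alpha,\alpha')\in\bar B}o(0,\alpha')\,o(s,\alpha).$$

Differentiate at $s=0$. Then multiply by $1/m$, which is the proportion of $g\in B$ fixing both lines. It follows that the mean over $B\times B$ of the $(j,k)$ term is congruent to the mean of $o(0,\alpha_k(g))\,o'(0,\alpha_j(g))$. By Lemma 1(a),
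$$\rho(I\mathcal X)\equiv-2\int_{I_2\mathcal X}\mathsf e\sum_{j,k}o(0,\alpha_k(g))\,o'(0,\alpha_j(g)),$$
where $j,k$ now run over all eigenlines. Since $\int_{IS}\mathsf e=\chi(|S|)$ for each sector $S$, the right side is $\mathsf G(\mathcal X)$. ∎

**Example.** Let $\mathcal X=[E^3/\mu_3]$, with $E=\mathbb C/\mathbb Z[e^{2\pi i/3}]$ and the diagonal action. Let $\tilde X$ be its crepant resolution. Take a flat metric whose class is $2\pi$ times a rational class.

Then $T_{\rm BCOV}=1$. Indeed, the identity of $\mu_3$ contributes the factor $\sum(-1)^{p+q}pq\binom3p\binom3q=0$, and the other elements fix no nonzero Fourier mode. The squared covolumes are rational, so $\tau(\mathcal X)\equiv0$ by (18).

There are 54 point sectors. Each contributes $-\frac32\log\frac{\Gamma(1/3)}{\Gamma(2/3)}$ to $\mathsf G$. Therefore
$$\tau(\tilde X)\equiv81\log\frac{\Gamma(1/3)}{\Gamma(2/3)}.$$

### 7.4 Theorem D

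The orbifold $\mathcal X=[S/\iota]$ is the square root stack of $X$ along $C$. Let $\gamma$ be the square of the holomorphic 2-form. On $X$ it has $a_C=\frac12$, so $w_C=1$.

For $(X,\gamma)$, formula (7) with the volume term added is the definition of $\tau(X,C)$ in [Z1]. The only difference is a multiple of $\log2\pi$ determined by the Betti numbers.

Since $|I\mathcal X|=X\sqcup C$, the pairs $(\mathcal X,\gamma)$ and $(X,\gamma)$ have the same total lattice index. By Theorem 8, $\tau(\mathcal X,\gamma)-\tau(X,\gamma)$ is a local term. The local data are the same at all points of $C$ and trivial elsewhere. So this difference is a universal multiple of $\chi(C)$.

It remains to compare $\tau(\mathcal X)$ with $\tau_M$. Use an invariant Ricci-flat metric. On a surface, Serre duality shows that $T_{\rm BCOV}$ is the inverse square of the analytic torsion of $\mathcal O$. On $\mathcal X$, that torsion is the geometric mean of the ordinary torsion of $S$ and the equivariant torsion $\tau_{\mathbb Z_2}(\iota)$. The ordinary torsion is $1$, again by Serre duality.

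Put $r=b_2(X)$. Then $\chi(C)=2r-20$, so $\chi(|I\mathcal X|)=3r-18$. Let $\tau_{\rm an}(C)$ be the analytic torsion of $C$, and $\mathrm{Vol}(C)$ the product of the volumes of its components. Formula (18) gives
$$\tau(\mathcal X)=-\log\Big(\mathrm{Vol}(S)^{\frac{14-r}4}\,\tau_{\mathbb Z_2}(\iota)\,\mathrm{Vol}(C)\,\tau_{\rm an}(C)\Big)+\text{const}.$$
The constant depends only on the Betti numbers of $X$ and $C$. The expression in brackets is the definition of $\tau_M(S,\iota)$. ∎
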